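\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathcal{T}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\be}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rk}{\mathrm{rk}}
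\numberwithin{equation}{section}

\begin{document}
\title{Abelian envelopes of braided categories of moderate growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a tensor ideal in a rigid braided category of moderate growth is the kernel of a monoidal functor to a tensor category if and only if it is prime, and that the quotient then has an abelian envelope. The same argument shows that simple commutative ind-algebras in symmetric tensor categories of moderate growth are exact. A variant gives rigidity for modules over simple self-dual $C_2$-cofinite vertex operator algebras.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{}
This paper is about the existence problem for abelian envelopes. Let $k$ be a field and let $\T$ be an essentially small additive $k$-linear rigid braided category. Typical examples are categories of tilting modules, diagram categories, and their quotients. By a \emph{tensor category} we mean a locally finite abelian rigid monoidal category over a field $K\supset k$ with $\End(\be)=K$. An \emph{abelian envelope} of $\T$ is a faithful monoidal functor to a tensor category $\T^{ab}$ with the following property: for every tensor category $\D$, restriction is an equivalence between exact monoidal functors $\T^{ab}\to\D$ and faithful monoidal functors $\T\to\D$ (cf.\ \cite{EHS}). Which categories have an envelope? More generally, which tensor ideals of $\T$ are of \emph{abelian type}, that is, are kernels of monoidal functors to tensor categories?

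The existence theorems of \cite{BEO} and \cite{C} require objects which split the morphisms of $\T$, and finding such objects is the hard step in applications; see also \cite{CEOP}. The systematic study of ideals of abelian type was begun by Coulembier, Etingof and Ostrik \cite{CEO2}. For tilting modules over quantum groups they construct envelopes attached to the finite cells. For symmetric categories in characteristic zero a general answer is due to O'Sullivan \cite{OS}, who treats the envelope as a field of fractions. We solve the problem for all braided categories of moderate growth, in every characteristic.

We say that $\T$ has \emph{moderate growth} if for every $X\in\T$ there is a constant $C$ with $\dim_k\End(X^{\ot n})\le C^n$ for all $n\ge1$. A tensor ideal $\cJ$ of morphisms is \emph{prime} if it is proper and $f\ot g\in\cJ$ implies $f\in\cJ$ or $g\in\cJ$.

\begin{theorem}\label{main env}
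Assume that $\T$ has moderate growth. For a tensor ideal $\cJ$ of $\T$ the following conditions are equivalent:

(1) $\cJ$ is prime;

(2) $\cJ$ is of abelian type;

(3) $\T/\cJ$ has an abelian envelope.

\noindent The envelope is braided, and each of its objects is the cokernel of a morphism coming from $\T$.
\end{theorem}

Some growth condition is needed. The second Delannoy category has faithful functors to tensor categories but no abelian envelope, see \cite{CHS}.

The field $K$ of the envelope can be larger than $k$: vector bundles on $\mathbb P^1$ have envelope $\mathrm{Vec}_{k(t)}$. This does not happen for the ideals of most interest. A \emph{thick ideal} is a class of objects closed under finite direct sums, retracts, and tensoring with arbitrary objects. It is \emph{prime} if it is proper and contains $X\ot Y$ only when it contains $X$ or $Y$.

\begin{theorem}\label{main thick}
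Assume that $k$ is algebraically closed and $\T$ has moderate growth. Let $\cI$ be a prime thick ideal. Let $\cJ$ be maximal among the tensor ideals which contain $\id_X$ precisely for $X\in\cI$. Then $\T/\cJ$ has an abelian envelope, and it is a tensor category over $k$.
\end{theorem}

In particular, every cell of tilting modules for a reductive group in characteristic $p$, finite or not, gives a symmetric tensor category. As a by-product, the categories $\C(\g,e,l,q)$ of Ostrik and Utiralova \cite{OU} exist for all nilpotent elements $e$. See Example \ref{tilting}.

\subsection{}
Our second result concerns algebras. Coulembier, Stroi\'nski and Zorman \cite{CSZ} proved that simple algebras in finite tensor categories are exact. It is asked in \cite[Question 6.1.4]{CEO1} whether simple commutative ind-algebras in symmetric tensor categories are exact, and the finite case is settled in \cite{CSZ}. The braided version of the question governs rigidity for extensions of vertex operator algebras. Criteria for it were given in \cite{CMSY}, and simple current ind-algebras were treated in \cite{SY}.

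\begin{theorem}\label{main alg}
Let $\C$ be a braided tensor category over $k$ of moderate growth, and let $A\in\Ind(\C)$ be a simple commutative algebra. Then the finitely generated local $A$-modules form a braided tensor category over the field $\Hom(\be,A)$. If $\C$ is symmetric, then $A$ is exact: the functor $\ot_A$ is exact on all $A$-modules.
\end{theorem}

This answers the question of \cite{CEO1} for moderate growth. When the braiding is not symmetric we prove nothing about non-local modules.

\subsection{}
The last result does not assume that any dualizable objects are given. The categories in it are the r-categories of \cite{BD}.

\begin{theorem}\label{main rigid}
Let $\D$ be a $k$-linear abelian braided monoidal category of moderate growth, with right exact tensor product and simple unit. Assume that there is an anti-equivalence $X\mapsto X'$ of $\D$ and isomorphisms $\Hom(X\ot W,\be)\simeq\Hom(W,X')$, natural in $X$ and $W$. Then $\D$ is rigid.
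\end{theorem}

\begin{corollary}\label{main voa}
Let $V=\bigoplus_{n\ge0}V_n$ be a simple, self-contragredient, $C_2$-cofinite complex vertex operator algebra with $\dim V_0=1$. Then its category of grading-restricted generalized modules is rigid.
\end{corollary}

The semisimple case of Theorem \ref{main rigid} is due to Etingof and Penneys \cite{EP}. Corollary \ref{main voa} was conjectured by Huang \cite{H2}; we are not aware of an earlier proof.

\subsection{}
Our use of maximal ideals follows \cite{OU}. There rigidity is never checked by hand. One divides by a maximal ideal, either a tensor ideal of tilting modules (\cite[Section 2.3]{OU}) or an ideal of an algebra (\cite[Theorem 5.13]{OU}), and a general theorem then supplies exactness. Both steps need finiteness: a finite cell in the first case and the theorem of \cite{CSZ} in the second. We make the unit object simple by a quotient or a localization. The new ingredient is Theorem \ref{simple}, which passes from simplicity to exactness without finiteness.

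Two other ideas are borrowed. Playing the $n!$ permutation braids against exponential growth comes from \cite{EP}. Extracting an identity of Cayley--Hamilton type from a relation among permutations goes back to Razmyslov \cite{R}. The localization in Section \ref{envelopes} is of the kind used in \cite{OS} and \cite{C}. We end with some questions in Section \ref{questions}.

\section{A braided Cramer's rule}\label{cramer}
All categories and functors are $k$-linear, and we suppress associativity constraints. In a tensor product of morphisms we write $X$ for $\id_X$. From now on $\T$ has moderate growth. We write $V^\vee$ for the dual of $V$ with evaluation $\ev:V\ot V^\vee\to\be$.

\subsection{Permutation braids}\label{braids}
Put $R_0=k$ and $R_n=R_{n-1}^{\oplus n}$, so that $\dim R_n=n!$. Let $Y$ be an object of a braided category with braiding $c$. For $1\le i\le n$ let
$$\gamma_i=c_{Y^{\ot(i-1)},Y}\ot Y^{\ot(n-i)}\in\End(Y^{\ot n});$$
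this braid moves the $i$-th strand to the front. We define linear maps $R_n\to\End(Y^{\ot n})$, $r\mapsto r_Y$, by induction. For $n=0$ we take scalars, and for $r=(r_1,\dots,r_n)\in R_n$ we set
\begin{equation}\label{rY}
r_Y=\sum_{i=1}^n\bigl(Y\ot(r_i)_Y\bigr)\circ\gamma_i .
\end{equation}
Since $n!$ grows faster than any exponential, moderate growth implies:
\begin{equation}\label{relation}
\text{for every $Y$ there are $n$ and $0\ne r\in R_n$ with $r_Y=0$.}
\end{equation}

\subsection{Local objects}\label{setting}
Let $\G\neq0$ be a Grothendieck category with a monoidal structure preserving colimits in each variable. Let $\T\to\G$ be a monoidal functor, which we omit from the notation. We assume given a full subcategory of $\G$, closed under subobjects and quotients, whose objects we call \emph{local}. We also assume given isomorphisms $c_{N,M}:N\ot M\to M\ot N$, defined whenever $N\in\T$ or $M$ is local, such that:

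(a) for $X\in\T$, the map $c_{X,M}$ is natural in $M\in\G$, and it is the braiding of $\T$ when $M\in\T$;

(b) for local $M$, the map $c_{N,M}$ is natural in $N\in\G$ and in $M$.

\noindent The main example is a braided category $\G$ with a braided functor from $\T$, all objects being local. The extra generality is needed only in Section \ref{algebras}.

Let $Y\in\T$ and let $\iota:Y'\to Y$ be a morphism in $\G$. For $r\in R_n$ put $r^\iota=r_Y\circ\iota^{\ot n}$. Let $\rk(\iota)$ be the least $n$ such that $r^\iota=0$ for some non-zero $r\in R_n$. It exists by \eqref{relation}, and $1\le\rk(\iota)\le\rk(\id_Y)$.

Fix $r=(r_1,\dots,r_n)\in R_n$ and $1\le j\le n$. Put
$$U_1=Y'^{\ot(j-1)},\quad U_2=Y'^{\ot(n-j)},\quad U=U_1\ot U_2,\quad V=Y^{\ot(n-1)},$$
so that $r_j^\iota:U\to V$. Consider the morphism
$$\Phi=r_Y\circ\bigl(\iota^{\ot(j-1)}\ot Y\ot\iota^{\ot(n-j)}\bigr):\ U_1\ot Y\ot U_2\to Y\ot V.$$

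\begin{lemma}\label{identity}
Let $q:Y\to M$ be a morphism with $M$ local and $q\iota=0$. Then
$$(q\ot V)\circ\Phi=(M\ot r_j^\iota)\circ(c_{U_1,M}\ot U_2)\circ(U_1\ot q\ot U_2).$$
\end{lemma}

\begin{proof}
Expand $r_Y$ using \eqref{rY}. By (a),
$$(q\ot V)\circ\gamma_i=\bigl(c_{Y^{\ot(i-1)},M}\ot Y^{\ot(n-i)}\bigr)\circ\bigl(Y^{\ot(i-1)}\ot q\ot Y^{\ot(n-i)}\bigr).$$
For $i\ne j$ the $i$-th input of $r_Y$ in $\Phi$ is $\iota$, so the $i$-th term vanishes. In the $j$-th term, (b) lets us move $\iota^{\ot(j-1)}$ through $c_{Y^{\ot(j-1)},M}$. This gives the formula.
\end{proof}

\begin{proposition}\label{section}
Assume that the cokernel $q:Y\to M$ of $\iota$ is local. Then there are $Z\in\G$, a non-zero morphism $\pi:Z\to\be$, and a morphism $s:M\ot Z\to Y$ such that
$$q\circ s=M\ot\pi.$$
If $Y'\in\T$, one can take $Z\in\T$.
\end{proposition}

\begin{proof}
Let $n=\rk(\iota)$. Choose $0\neq r\in R_n$ with $r^\iota=0$, and choose $j$ with $r_j\ne0$. By minimality of $n$ we have $r_j^\iota\ne0$.

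Now $\Phi\circ(U_1\ot\iota\ot U_2)=r^\iota=0$. Since $\ot$ is right exact, $\Phi$ factors through a morphism $\bar\Phi:U_1\ot M\ot U_2\to Y\ot V$. Put
$$s_0=\bar\Phi\circ(c_{U_1,M}^{-1}\ot U_2):\ M\ot U\to Y\ot V.$$
Lemma \ref{identity} gives $(q\ot V)\circ s_0=M\ot r_j^\iota$. It remains to take
$$Z=U\ot V^\vee,\qquad\pi=\ev\circ(r_j^\iota\ot V^\vee),\qquad s=(Y\ot\ev)\circ(s_0\ot V^\vee).$$
Here $\pi\ne0$, since $\pi$ corresponds to $r_j^\iota$ under $\Hom(U,V)\simeq\Hom(U\ot V^\vee,\be)$.
\end{proof}

\begin{example}
Let $\iota$ be a linear map of rank $m$ between finite dimensional complex vector spaces. Then $\rk(\iota)=m+1$ and $r$ is the antisymmetrizer. The coordinates of $\pi$ are the $m\times m$ minors of $\iota$, up to a common factor, and $s$ is given by Cramer's rule.
\end{example}

\subsection{Simplicity implies rigidity}

\begin{theorem}\label{simple}
Assume that the unit object of $\G$ is simple. Let $M$ be a local quotient of an object $Y\in\T$. Then

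(1) $M$ has a dual $M^\vee$, which is a subobject of $Y^\vee$;

(2) $M$ has finite length.
\end{theorem}

\begin{proof}
Every non-zero morphism $\pi:Z\to\be$ is an epimorphism. Hence so are $\pi\ot N$ and $N\ot\pi$ for all $N$.

(1) Let $q:Y\to M$ be the quotient map. Apply Proposition \ref{section} to its kernel to get $\pi$ and $s$. Let $[M,-]$ be the right adjoint of $M\ot-$, and let
$$\mu_M^N:[M,\be]\ot N\to[M,N]$$
be the canonical map. It suffices to show that $\mu^N_M$ is invertible for all $N$. Then $[M,\be]$ is a dual of $M$, and it embeds in $[Y,\be]=Y^\vee$. Note that $\mu_Y^N$ is invertible.

Composition with $q$ and with $s$ gives morphisms
$$q^N:[M,N]\to[Y,N],\qquad s^N:Z\ot[Y,N]\to[M,N].$$
Passing to adjoints one checks that
\begin{gather*}
s^N\circ(Z\ot q^N)=\pi\ot[M,N],\\
s^N\circ(Z\ot\mu^N_Y)=\mu^N_M\circ(s^{\be}\ot N),\qquad q^N\circ\mu^N_M=\mu^N_Y\circ(q^{\be}\ot N).
\end{gather*}
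By the first formula $s^N$ is an epimorphism, and by the second so is $\mu_M^N$. Let $\kappa:L\to[M,\be]\ot N$ be the kernel of $\mu^N_M$. The third formula gives $(q^{\be}\ot N)\circ\kappa=0$. Using the first formula for the object $\be$ we get
$$\kappa\circ(\pi\ot L)=\pi\ot\kappa=(s^{\be}\ot N)\circ\bigl(Z\ot((q^{\be}\ot N)\circ\kappa)\bigr)=0.$$
Hence $\kappa=0$.

(2) Consider subobjects $Y'\subsetneq Y''$ of $Y$ containing the kernel of $Y\to M$, with inclusions $\iota$ and $\iota''$ into $Y$. We claim that $\rk(\iota)<\rk(\iota'')$. This bounds the length of $M$ by $\rk(\id_Y)$.

Let $n=\rk(\iota'')$. Choose $0\ne r\in R_n$ with $r^{\iota''}=0$, and $j$ with $r_j\ne0$. The objects $Y/Y'$ and $N=Y''/Y'$ are local; let $u:N\to Y/Y'$ be the inclusion. Apply Lemma \ref{identity} to $Y\to Y/Y'$ and precompose with $U_1\ot\iota''\ot U_2$. The left hand side vanishes, because $\iota$ factors through $\iota''$. By (b), the right hand side is $u\ot r_j^\iota$ precomposed with an epimorphism. So $u\ot r_j^\iota=0$, and therefore
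$$u\circ(N\ot\pi)=0,\qquad\text{where }\pi=\ev\circ(r^\iota_j\ot V^\vee).$$
Since $u\ne0$, we must have $\pi=0$. Thus $r_j^\iota=0$ and $\rk(\iota)\le n-1$.
\end{proof}

\section{Abelian envelopes}\label{envelopes}
In Sections \ref{localization} and \ref{proof env} we assume that the zero ideal of $\T$ is prime.

\subsection{Making the unit simple}\label{localization}
Let $\cP$ be the category of $k$-linear presheaves on $\T$. It is a closed braided Grothendieck category under Day convolution, and it contains $\T$ as a full subcategory of projective generators.

\begin{lemma}\label{fgf}
For every $f:X\to Y$ in $\T$ there are morphisms $0\ne\pi:Z\to\be$ and $g:Y\ot Z\to X$ in $\T$ such that $f\circ g\circ(f\ot Z)=f\ot\pi$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{section} in $\G=\cP$ to $\iota=f$. The morphism $Y\ot\pi-s\circ(q\ot Z)$ is killed by $q$. Its source $Y\ot Z$ is projective, so it equals $f\circ g$ for some $g$. Now precompose with $f\ot Z$.
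\end{proof}

Call $P\in\cP$ \emph{torsion} if for every $X\in\T$ and every $x:X\to P$ there is a non-zero $\pi:Z\to\be$ in $\T$ with $x\circ(\pi\ot X)=0$. If $\pi_1$ and $\pi_2$ are non-zero morphisms to $\be$, then $\pi_1\ot\pi_2$ is non-zero and factors through both. It follows that torsion presheaves are closed under subobjects, quotients, extensions and direct sums.

Let $\B$ be the quotient of $\cP$ by the torsion presheaves, see \cite{G}. It is a Grothendieck category, and the quotient functor $a:\cP\to\B$ is exact and preserves colimits. Its right adjoint identifies $\B$ with the \emph{closed} presheaves, that is, those $S$ with $\Hom(P,S)=\Ext^1(P,S)=0$ for all torsion $P$.

\begin{lemma}\label{sheaves}
(1) The category $\B$ is closed braided monoidal, and $a$ is a braided monoidal functor.

(2) The functor $\T\to\B$ is faithful.

(3) The unit object of $\B$ is simple.
\end{lemma}

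\begin{proof}
(1) For $X\in\T$ the functor $X\ot-$ on $\cP$ is precomposition with tensoring by a dual of $X$. So it is exact, and its two adjoints are functors of the same kind. It preserves torsion presheaves, since the braiding lets us move $\pi$ past any object. By adjunction it preserves closed presheaves too.

If $S$ is closed and $P$ is arbitrary, then $[P,S]$ is a limit of presheaves $X^\vee\ot S$, so it is closed. Day's theorem \cite{Da} says that a reflective subcategory stable under all the functors $[P,-]$ inherits a closed monoidal structure for which the reflection is monoidal. The braiding descends along with it.

(2) For $0\ne f:X\to Y$ in $\T$ and $\pi\ne0$ we have $f\circ(\pi\ot X)=\pi\ot f\ne0$. So objects of $\T$ have no non-zero torsion subobjects, and $a(f)\ne0$.

(3) By (2) the unit is non-zero. Its subobjects have the form $a(P)$ with $P\subset\be$. If $P\ne0$, it contains the image of some non-zero $\pi:Z\to\be$. For any $x:X\to\be$ we have $x\circ(\pi\ot X)=\pi\circ(Z\ot x)$. Hence $\be/P$ is torsion.
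\end{proof}

Let $\T^{ab}\subset\B$ be the full subcategory of objects of finite length.

\begin{proposition}\label{tensor}
The category $\T^{ab}$ is a braided tensor category over the field $K=\End_\B(\be)$, and $\B\simeq\Ind(\T^{ab})$. Every object of $\T^{ab}$ is the cokernel of a morphism of $\T$.
\end{proposition}

\begin{proof}
Theorem \ref{simple} applies to $\G=\B$. So the objects of $\T$ have finite length in $\B$. They generate $\B$, hence $\B\simeq\Ind(\T^{ab})$ and $\T^{ab}$ consists of the quotients of objects of $\T$. In particular $\T^{ab}$ is closed under $\ot$.

A subobject of $Y\in\T$ in $\B$ is a directed union of images of morphisms of $\T$. Having finite length, it is one such image. This proves the last assertion.

By Theorem \ref{simple} every $M\in\T^{ab}$ has a dual in $\T^{ab}$, and by the braiding it has duals on both sides. The commutative ring $K$ is a field, since $\be$ is simple. Finally, the dimension of $\Hom(M,N)\simeq\Hom(\be,M^\vee\ot N)$ over $K$ is at most the length of $M^\vee\ot N$.
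\end{proof}

\subsection{The universal property}\label{proof env}

\begin{proposition}\label{universal}
The functor $\T\to\T^{ab}$ is an abelian envelope.
\end{proposition}

\begin{proof}
Let $\D$ be a tensor category. Monoidal functors $F:\T\to\Ind(\D)$ are equivalent to monoidal functors $\hat F:\cP\to\Ind(\D)$ preserving colimits. Assume that $F$ is faithful and takes values in $\D$. Then $F(\pi)$ is an epimorphism for every non-zero $\pi:Z\to\be$, since the unit of $\D$ is simple.

We first show that $\hat F$ is exact. Let $f:X\to Y$ be a morphism of $\T$, and take $\pi,g$ as in Lemma \ref{fgf}. Put
$$p=X\ot\pi-g\circ(f\ot Z):\ X\ot Z\to X.$$
Then $f\circ p=0$. On $\ker F(f)\ot F(Z)$ the map $F(p)$ agrees with $\id\ot F(\pi)$, so the image of $F(p)$ is all of $\ker F(f)$. Now compute the derived functor $L_1\hat F$ on the cokernel of $f$, using a projective resolution that starts with $f$. Since $p$ factors through the next term of the resolution, the result is zero. Every presheaf is a filtered colimit of such cokernels, and $L_1\hat F$ commutes with filtered colimits. So $L_1\hat F=0$.

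Next, let $P$ be torsion and let $x:X\to P$ with $X\in\T$. Then $\hat F(x)$ is killed by an epimorphism $F(\pi\ot X)$, so $\hat F(x)=0$. Hence $\hat F(P)=0$.

Thus $\hat F$ factors, uniquely up to unique isomorphism, through an exact monoidal functor $\B\to\Ind(\D)$ preserving colimits. By Proposition \ref{tensor} this functor is the ind-extension of an exact monoidal functor $\T^{ab}\to\D$.

Conversely, an exact monoidal functor $\T^{ab}\to\D$ is faithful, since $M\ot M^\vee\to\be$ is an epimorphism for $M\neq0$. Its restriction $F$ to $\T$ is therefore faithful. Its ind-extension composed with $a$ is $\hat F$, because both preserve colimits and agree on $\T$. So the two constructions are mutually inverse, on functors and on their natural transformations.
\end{proof}

\subsection{Proof of Theorem \ref{main env}}
The category $\T/\cJ$ is again rigid, braided and of moderate growth. So (1) implies (3) and the final assertions, by Propositions \ref{tensor} and \ref{universal}. Clearly (3) implies (2). Finally (2) implies (1), since in a tensor category the tensor product of two non-zero morphisms is non-zero. \qed

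\subsection{Proof of Theorem \ref{main thick}}
The morphisms factoring through objects of $\cI$ form a tensor ideal of the required kind, so a maximal $\cJ$ exists by Zorn's lemma. Replace $\T$ by $\T/\cJ$. Then tensor products of non-zero objects are non-zero. By maximality, every non-zero tensor ideal contains the identity of a non-zero object.

Suppose that $f\ot g=0$ with $f,g\ne0$. The morphisms $f_1$ with $f_1\ot g=0$ form a non-zero tensor ideal. So $S\ot g=0$ for some object $S\ne0$. Repeating the argument for $g$ gives $S\ot T=0$ for some object $T\ne0$, a contradiction. Hence the zero ideal is prime, and $\T^{ab}$ exists.

Let $\lambda\in K$. By the definition of the quotient category, $\lambda$ is represented by a morphism $P\to\be$ in $\cP$ with $0\ne P\subset\be$. So there are morphisms $\pi,\pi':Z\to\be$ in $\T$ with $\pi\ne0$ and $\lambda\pi=\pi'$. The tensor ideal generated by $\pi$ contains $\id_T$ for some $T\ne0$. That is, $\id_T=u\circ(W\ot\pi)\circ v$ for suitable $W,u,v$ in $\T$. Then
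$$\lambda\,\id_T=u\circ(W\ot\pi')\circ v$$
lies in the finite dimensional $k$-algebra $\End_\T(T)$. So $\lambda$ is algebraic over $k$, and $K=k$. \qed

\begin{example}\label{tilting}
A thick ideal $\cI$ which is maximal among those not containing a given object $T$ is prime. Indeed, suppose that $X\ot Y\in\cI$ with $X,Y\notin\cI$. The thick ideal $\{S\mid S\ot Y\in\cI\}$ is larger than $\cI$, so it contains $T$. Then $\{S\mid T\ot S\in\cI\}$ is larger than $\cI$, so it contains $T$ and hence $T^\vee\ot T$. But $T$ is a retract of $T\ot T^\vee\ot T$, a contradiction.

Categories of tilting modules have moderate growth, since $\dim\End(X^{\ot n})\le(\dim X)^{2n}$. So Theorem \ref{main thick} applies in the following cases.

(1) Let $T$ be an indecomposable tilting module for a reductive group over an algebraically closed field of characteristic $p$. The tilting modules which do not generate $T$ form the largest thick ideal not containing $T$. We get a symmetric tensor category over that field in which exactly these modules vanish.

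(2) We use the notation and the bounds on $l$ of \cite[Section 2]{OU}. The thick ideal $\T(\g,q)_{A_e}$ has a unique cover in the finite lattice of thick ideals, see \cite{O} and \cite[Section 2.3]{OU}. So it is prime. Hence $\T(\g,q)/\cI_e$ has an abelian envelope over $\mathbb C$ for every nilpotent $e$. This is proved in \cite{CEO2} for distinguished $e$, and is expected in general in \cite[Section 6.3]{OU}.
\end{example}

\section{Simple commutative algebras}\label{algebras}
\subsection{Local modules}
Let $\C$ and $A$ be as in Theorem \ref{main alg}. Let $\G$ be the category of right $A$-modules $(N,\rho_N)$ in $\Ind(\C)$. We give $N$ the left action $\rho_N\circ c_{N,A}^{-1}$, which makes $\G$ monoidal under $\ot_A$. A module $M$ is \emph{local} if $\rho_M\circ c_{A,M}\circ c_{M,A}=\rho_M$. It is \emph{finitely generated} if it is a quotient of a free module $X\ot A$ with $X\in\C$.

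We recall the following standard facts, see \cite{P,Sch}. Local modules are closed under subquotients and $\ot_A$, and they form a braided category. The braiding $c_{N,M}$ of $\Ind(\C)$ induces an isomorphism $N\ot_AM\simeq M\ot_AN$ whenever $N$ is free or $M$ is local. These isomorphisms satisfy (a) and (b) of Section \ref{setting} for $\T=\C$ and the free module functor.

\subsection{Proof of Theorem \ref{main alg}}
Since $A$ is commutative, its submodules are ideals. So the unit of $\G$ is simple, and its endomorphism ring $\Hom(\be,A)$ is a field.

Let $M$ be a finitely generated local module. By Theorem \ref{simple} it has finite length and has a dual $M^\vee$ in $\G$. Modules of finite length are finitely generated. So the finitely generated local modules form an abelian category, closed under $\ot_A$.

The functor $\Hom_A(M^\vee,-)\simeq\Hom_A(A,-\ot_AM)$ preserves filtered colimits, so $M^\vee$ is finitely generated. It is also local. Indeed, $M$ is local precisely when the isomorphisms $c_{N,M}$, for $N$ free, are natural with respect to the module map $A\ot A\to A$. For free $N$ the map $c_{N,M^\vee}$ is the mate of $c_{N,M}^{-1}$, so this naturality passes to $M^\vee$.

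Thus our category is rigid. Its Hom spaces are finite dimensional over $\Hom(\be,A)$, as in Proposition \ref{tensor}.

If $\C$ is symmetric, every module is local. Every module is then a directed union of dualizable submodules, so tensoring with it is exact. \qed

\begin{remark}
Every non-zero commutative algebra in $\Ind(\C)$ has a maximal ideal. So each such algebra gives a braided tensor category after passing to a simple quotient, as happens in the finite setting of \cite[Section 5]{OU}.
\end{remark}

\section{Categories with a duality}
\subsection{Proof of Theorem \ref{main rigid}}
Let $X\in\D$ be non-zero and let $\ev:X\ot X'\to\be$ correspond to $\id_{X'}$. This pairing is \emph{perfect}: it induces bijections
$$\Hom(W,X')\simeq\Hom(X\ot W,\be),\qquad\Hom(W,X)\simeq\Hom(W\ot X',\be).$$
The second one holds because $X\mapsto X'$ is an anti-equivalence. Put $T=X'\ot X$. The pairing $\tau=\ev\circ c_{X',X}:T\to\be$ is perfect too. Define
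$$\alpha=\ev\ot X:X\ot T\to X,\qquad\alpha'=X'\ot\ev:T\ot X'\to X',$$
$$b=\tau\circ(X'\ot\alpha)=\tau\circ(\alpha'\ot X):T\ot T\to\be.$$
Let $\kappa:L\to T$ be the kernel of the morphism $T\to T'$ corresponding to $b$. Since $\tau$ is perfect, a morphism $w:W\to T$ factors through $L$ if and only if $\alpha\circ(X\ot w)=0$. One should think of $L$ as the tensors that act on $X$ by zero, and of $\tau$ as the trace.

\emph{Step 1: $\tau\kappa=0$.} Otherwise $\tau\kappa$ is an epimorphism, since $\be$ is simple. By \eqref{relation} there is a least $n\ge 1$ such that $r_X=0$ for some non-zero $r\in R_n$. Let $j$ be the least index with $r_j\ne0$. Then $(r_j)_X\ne0$. Write $V=X^{\ot(n-1)}$ and expand the zero morphism
\begin{equation}\label{closure}
(\tau\ot V)\circ\bigl(X'\ot(r_X\circ\gamma_j^{-1})\bigr)\circ(\kappa\ot V):\ L\ot V\to V
\end{equation}
using \eqref{rY}. The terms with $i<j$ vanish by the choice of $j$. The term with $i=j$ is $\tau\kappa\ot(r_j)_X$.

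For $i>j$, naturality of the braiding gives $\gamma_i\circ\gamma_j^{-1}=(X\ot\gamma_j^{-1})\circ\gamma_i$. So the $i$-th term factors through $(\tau\ot V)\circ(X'\ot\gamma_i)\circ(\kappa\ot V)$. By the hexagon axiom and naturality, this morphism equals
$$\bigl((\alpha\circ(X\ot\kappa))\ot X^{\ot(n-2)}\bigr)\circ\bigl(c_{L\ot X^{\ot(i-2)},X}\ot X^{\ot(n-i)}\bigr)=0.$$
Hence \eqref{closure} says that $(r_j)_X\circ(\tau\kappa\ot V)=0$. This is impossible, since $\tau\kappa\ot V$ is an epimorphism.

\emph{Step 2: the coevaluation.} Let $S\mapsto{}'S$ be the anti-equivalence inverse to $S\mapsto S'$, so that $\Hom(W\ot S,\be)\simeq\Hom(W,{}'S)$. Applying it to the monomorphism $T/L\to T'$, we see that $b$ defines an epimorphism $T\to{}'(T/L)$. By Step 1, $\tau$ defines a morphism $\be\to{}'(T/L)$. This morphism is non-zero, hence a monomorphism.

Let $P$ be the fibre product of these two maps. It comes with a monomorphism $p:P\to T$ and an epimorphism $\pi:P\to\be$ such that $b\circ(p\ot T)=\pi\ot\tau$. Since $\tau$ is perfect, this means that
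\begin{equation}\label{zig}
\alpha'\circ(p\ot X')=\pi\ot X'.
\end{equation}
We have $\ev\circ(\alpha\ot X')=\ev\circ(X\ot\alpha')$, and $\ev$ is perfect. So \eqref{zig} implies
\begin{equation}\label{zag}
\alpha\circ(X\ot p)=X\ot\pi.
\end{equation}
By \eqref{zig},
$$\pi\ot\kappa=(\alpha'\ot X)\circ(p\ot\kappa)=(X'\ot\alpha)\circ(p\ot\kappa)=0,$$
so $L=0$. By \eqref{zag}, the restriction of $p$ to $\ker\pi$ factors through $L$. Hence $\pi$ is an isomorphism. Now \eqref{zig} and \eqref{zag} say that $p\pi^{-1}:\be\to X'\ot X$ is a coevaluation for $\ev$. The braiding gives the dual on the other side. \qed

\subsection{Proof of Corollary \ref{main voa}}
By \cite{H1}, the modules in question form a finite abelian category with a braided monoidal structure. The tensor product is right exact and the unit is $V$. Taking contragredients is an anti-equivalence, and there are natural isomorphisms $\Hom(X\ot W,V')\simeq\Hom(W,X')$, see \cite{ALSW}. By assumption $V'\simeq V$ is simple.

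There are finitely many simple objects. So right exactness gives a constant $C$ with $\ell(X\ot Y)\le C\,\ell(X)\ell(Y)$, where $\ell$ is the length. Since $\dim\End(N)\le\ell(N)^2$, the category has moderate growth. Theorem \ref{main rigid} applies. \qed

\begin{remark}
McRae \cite{M} showed that this category is a factorizable ribbon category whenever it is rigid. So every $V$ as in Corollary \ref{main voa} has a class in the non-semisimple Witt group studied in \cite{OU}.
\end{remark}

\section{Questions}\label{questions}
\subsection{Non-local modules}
Locality is used in Lemma \ref{identity} to move $\iota$ through a crossing, and we do not see how to avoid this. For finite categories it is unnecessary, by \cite{CSZ}.

\begin{question}
In the situation of Theorem \ref{main alg}, is every finitely generated $A$-module dualizable?
\end{question}

\subsection{The categories attached to cells}
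Our construction says little about the simple objects of $\T^{ab}$.

\begin{question}
Which of the categories in Example \ref{tilting} (1) have enough projective objects? How are their simple objects parametrized?
\end{question}

\begin{thebibliography}{CMSY}

\bibitem[ALSW]{ALSW} R.~Allen, S.~Lentner, C.~Schweigert, S.~Wood, Duality structures for module categories of vertex operator algebras and the Feigin Fuchs boson, arXiv:2107.05718.

\bibitem[BEO]{BEO} D.~Benson, P.~Etingof, V.~Ostrik, New incompressible symmetric tensor categories in positive characteristic, Duke Math. J. 172 (2023), 105--200.

\bibitem[BD]{BD} M.~Boyarchenko, V.~Drinfeld, A duality formalism in the spirit of Grothendieck and Verdier, Quantum Topol. 4 (2013), 447--489.

\bibitem[C]{C} K.~Coulembier, Monoidal abelian envelopes, Compos. Math. 157 (2021), 1584--1609.

\bibitem[CEO1]{CEO1} K.~Coulembier, P.~Etingof, V.~Ostrik, Incompressible tensor categories, Adv. Math. 457 (2024).

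\bibitem[CEO2]{CEO2} K.~Coulembier, P.~Etingof, V.~Ostrik, Tensor ideals of abelian type and quantum groups, arXiv:2511.08859.

\bibitem[CEOP]{CEOP} K.~Coulembier, P.~Etingof, V.~Ostrik, B.~Pauwels, Monoidal abelian envelopes with a quotient property, J. Reine Angew. Math. 794 (2023), 179--214.

\bibitem[CHS]{CHS} K.~Coulembier, N.~Harman, A.~Snowden, Universal properties of Delannoy categories, preprint, 2025.

\bibitem[CSZ]{CSZ} K.~Coulembier, M.~Stroi\'nski, T.~Zorman, Simple algebras and exact module categories, arXiv:2501.06629.

\bibitem[CMSY]{CMSY} T.~Creutzig, R.~McRae, K.~Shimizu, H.~Yadav, Commutative algebras in braided monoidal categories and rigidity, arXiv:2409.14618.

\bibitem[D]{Da} B.~Day, A reflection theorem for closed categories, J. Pure Appl. Algebra 2 (1972), 1--11.

\bibitem[EHS]{EHS} I.~Entova-Aizenbud, V.~Hinich, V.~Serganova, Deligne categories and the limit of categories $\mathrm{Rep}(GL(m|n))$, Int. Math. Res. Not. 2020, no. 15, 4602--4666.

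\bibitem[EP]{EP} P.~Etingof, D.~Penneys, Rigidity of non-negligible objects of moderate growth in semisimple braided categories, arXiv:2412.17681.

\bibitem[G]{G} P.~Gabriel, Des cat\'egories ab\'eliennes, Bull. Soc. Math. France 90 (1962), 323--448.

\bibitem[H1]{H1} Y.-Z.~Huang, Cofiniteness conditions, projective covers and the logarithmic tensor product theory, J. Pure Appl. Algebra 213 (2009), 458--475.

\bibitem[H2]{H2} Y.-Z.~Huang, Representations of vertex operator algebras and braided finite tensor categories, Contemp. Math. 497 (2009), 97--111.

\bibitem[M]{M} R.~McRae, On rationality for $C_2$-cofinite vertex operator algebras, arXiv:2108.01898.

\bibitem[O]{O} V.~Ostrik, Tensor ideals in the category of tilting modules, Transform. Groups 2 (1997), 279--287.

\bibitem[OU]{OU} V.~Ostrik, A.~Utiralova, A non-semisimple Witt class, arXiv:2602.10519.

\bibitem[OS]{OS} P.~O'Sullivan, Super Tannakian hulls, arXiv:2012.15703.

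\bibitem[P]{P} B.~Pareigis, On braiding and dyslexia, J. Algebra 171 (1995), 413--425.

\bibitem[R]{R} Yu.~P.~Razmyslov, Trace identities of full matrix algebras over a field of characteristic zero, Math. USSR Izv. 8 (1974), 727--760.

\bibitem[S]{Sch} P.~Schauenburg, The monoidal center construction and bimodules, J. Pure Appl. Algebra 158 (2001), 325--346.

\bibitem[SY]{SY} K.~Shimizu, H.~Yadav, Ribbon categories from ind-exact algebras: simple current case, arXiv:2603.28215.

\end{thebibliography}

\end{document}
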